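\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\newtheorem{question}[thm]{Question}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\del}{\partial}
\newcommand{\vol}{\mathrm{vol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Branched Deformations of Coassociative Submanifolds of $G_2$-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
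\maketitle

\begin{abstract}
Let $P$ be a compact coassociative submanifold of a 7-manifold with a closed $G_2$-structure. Consider a multivalued self-dual harmonic 2-form on $P$ whose graph is an immersed 4-manifold $M$, nowhere tangent to a whole fiber of $\Lambda^+P$. This article shows that every such form is the initial velocity of a family of coassociative immersions of $M$ emerging from a multiple of $P$. The degree and the ramification are arbitrary, and no genericity is assumed. In particular, the result applies to all non-degenerate $\Z_2$-harmonic self-dual 2-forms. The families persist when the $G_2$-structure is perturbed. As an application, we find embedded coassociatives that collapse onto branched covers of any given degree in compact manifolds with holonomy $G_2$.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A 4-dimensional submanifold $P$ of a 7-manifold $X$ with a $G_2$-structure $\ph$ is {\bf coassociative} if $\ph|_P=0$. When $\ph$ is torsion-free, these submanifolds are calibrated \cite{HL}. McLean \cite{McLean} identified the normal bundle of $P$ with $\Lambda^+P$, and proved that if $P$ is compact then every self-dual harmonic 2-form on $P$ is tangent to a family of coassociatives. The moduli space is therefore a manifold of dimension $b^+(P)$. It is usually not compact. One of its possible degenerations, the formation of an isolated conical singularity, was studied by Lotay \cite{Lotay}. This article concerns a different one, in which a family of coassociatives converges as currents to a multiple $Q[P]$ of a smooth coassociative.

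Such a family is described to first order by a $Q$-valued self-dual harmonic 2-form on $P$. The basic example is a {\bf $\Z_2$-harmonic self-dual 2-form}: a triple $(\mathcal Z,\ell,\alpha)$ in which $\mathcal Z\subset P$ is a closed surface, $\ell\to P-\mathcal Z$ is a flat real line bundle with holonomy $-1$ around $\mathcal Z$, and $\alpha$ is a bounded section of $\Lambda^+\otimes\ell$ with $d\alpha=0$. It is {\bf non-degenerate} if it vanishes along $\mathcal Z$ to order exactly $1/2$ (see Definition \ref{nondeg}). Forms of this kind also appear in Taubes's compactness theorem for the Vafa-Witten equations \cite{TaubesVW}. One is led to ask whether McLean's theorem extends to them.

\begin{question}\label{question}
{\it Is a multivalued self-dual harmonic 2-form on $P$ tangent to a family of coassociative submanifolds emerging from $Q[P]$?}
\end{question}

Donaldson \cite{DonMulti} raised the corresponding question for special Lagrangians. He \cite{He} answered it for non-degenerate $\Z_2$-harmonic 1-forms; see also the recent preprint \cite{SLmulti}. For coassociatives, the unbranched case follows by applying McLean's theorem to a covering space. To our knowledge, the only branched cases known are those that reduce to complex or special Lagrangian geometry. The difficulty is that the branch set is a free boundary, and that the curvature of the desired submanifolds blows up along it.

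The present work answers Question \ref{question} affirmatively for all non-degenerate $\Z_2$-harmonic forms, and for a much larger class of forms of any degree whose branch sets may be singular.

\subsection{Main Results}

Throughout, $\ph$ is a closed $G_2$-structure and $P\subset X$ is a compact, connected coassociative. We orient $P$ so that $v\mapsto\iota_v\ph|_P$ identifies its normal bundle with $\pi:\Lambda^+P\to P$, and write $\exp$ for the normal exponential map. Let $\lambda$ be the tautological 2-form on the total space of $\Lambda^+P$, so that $\alpha^*\lambda=\alpha$ for every local section $\alpha$. Then $\alpha$ is harmonic precisely when $d\lambda$ vanishes on its graph. This condition still makes sense when the graph has several sheets.

\begin{defn}\label{regular}
A {\bf multivalued harmonic form} on $P$ is a smooth map $f:M\to\Lambda^+P$ from a closed 4-manifold such that $f^*d\lambda=0$. It is {\bf regular} if the following hold.
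\begin{assumption}\label{A1} (Smooth graph) The map $f$ is an immersion.\end{assumption}
\begin{assumption}\label{A2} (Rank) The projection $\varpi=\pi\circ f:M\to P$ has rank at least 2 everywhere. Equivalently, no tangent space of the graph contains a whole fiber of $\Lambda^+P$.\end{assumption}
\end{defn}

Nothing is assumed about the set of critical points of $\varpi$. The first result is that regular forms always integrate.

\begin{thm}\label{main}
Let $f:M\to\Lambda^+P$ be a regular multivalued harmonic form.
\begin{enumerate}
\item[(i)] The map $\varpi$ has finite fibers, and $M$ has an orientation for which its Jacobian is non-negative. Let $Q\geq1$ be its degree.
\item[(ii)] There is a smooth family of immersions $f_\e:M\to\Lambda^+P$ for $|\e|<\e_0$, with $f_0=f$, such that
$$\iota_\e=\exp(\e f_\e):M\longrightarrow X$$
is a coassociative immersion for each $\e\neq0$. If $f$ is an embedding, so is $\iota_\e$.
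\item[(iii)] As $\e\to0$, the maps $\iota_\e$ converge to $\varpi$ in $C^\infty$, and $(\iota_\e)_*[M]\to Q[P]$ as currents.
\end{enumerate}
\end{thm}

\begin{cor}\label{Z2cor}
The closure of the graph of a non-degenerate $\Z_2$-harmonic self-dual 2-form $(\mathcal Z,\ell,\alpha)$ is a regular multivalued harmonic form. Consequently, $\alpha$ is tangent to a family of coassociative immersions of the branched double cover of $P$ determined by $\ell$, which converge to $2[P]$. They are embeddings if $\alpha$ has no zeros on $P-\mathcal Z$.
\end{cor}

The second result describes all nearby solutions and allows the $G_2$-structure to vary. Let $\ph_\tau$, for $\tau$ near $0\in\R^n$, be a smooth family of closed $G_2$-structures with $\ph_0=\ph$ and $\ph_\tau|_P=0$. Any family for which $\ph_\tau|_P$ is exact can be put in this form by an isotopy, because $P$ then extends to a smooth family of coassociatives \cite[\S12.3]{Joyce07}. We use $v\mapsto\iota_v\ph_\tau|_P$ to identify $\Lambda^+P$ with the self-dual forms of the metric induced by $\ph_\tau$.

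\begin{thm}\label{mainb}
Let $f$ be a regular multivalued harmonic form. There is a smooth family of immersions $f_{\e,\tau,\xi}:M\to\Lambda^+P$, defined for $(\e,\tau,\xi)$ near the origin of $\R\times\R^n\times\R^{b^+(M)}$ and equal to $f$ at the origin, with the following properties.
\begin{enumerate}
\item[(i)] If $\e\neq0$, then $\exp(\e f_{\e,\tau,\xi})$ is coassociative for $\ph_\tau$.
\item[(ii)] If $\e=0$, then $f_{0,\tau,\xi}$ is a regular multivalued harmonic form for the metric induced by $\ph_\tau$.
\item[(iii)] There is a $C^\infty$-neighborhood of $f$ such that, for all small $(\e,\tau)$, every map in it with the property in (i) or (ii) is equal to $f_{\e,\tau,\xi}$ for exactly one $\xi$, up to a reparameterization near the identity.
\end{enumerate}
\end{thm}

The case $\e=0$ is a statement about Riemannian 4-manifolds alone. It is the counterpart for self-dual 2-forms of Donaldson's deformation theorem \cite{DonMulti}, without a smoothness hypothesis on the branch set.

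\begin{cor}\label{metriccor}
Let $f$ be a regular multivalued harmonic form on a closed, connected, oriented Riemannian 4-manifold $(P,g_0)$, and let $g_\tau$ be a smooth family of metrics. For each small $\tau$, the regular multivalued harmonic forms of $g_\tau$ near $f$, modulo reparameterization, form a non-empty manifold of dimension $b^+(M)$.
\end{cor}

Because the neighborhoods in Theorem \ref{mainb} do not shrink as $\e\to0$, an entire degeneration can be carried from a flat orbifold to its resolution. This gives the third result.

\begin{thm}\label{mainc}
Let $(X,\widetilde\ph_t)$ be Joyce's family of compact manifolds with holonomy $G_2$ recalled in Section \ref{joycesection}, and let $Q\geq2$. For all sufficiently small $t$, the manifold $(X,\widetilde\ph_t)$ contains an embedded coassociative $P$ and a smooth family of compact, connected, embedded coassociatives converging to $Q[P]$. The limiting map to $P$ has finite fibers and non-empty branch set.
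\end{thm}

\begin{rem}
Every smooth spectral cover in the canonical bundle of a compact K\"ahler surface is regular (Example \ref{spectral}). Thus the theorems allow ramification of any order, as well as branch sets with cusps. They also apply to some $P$ with $b^+(P)=0$, for which McLean's theorem gives no deformations (Example \ref{rigid}).
\end{rem}

\begin{rem}
We do not treat forms whose graphs fail to be immersed, such as $\Z_2$-harmonic forms whose leading coefficient has zeros. We do not know whether Assumption \ref{A2} follows from Assumption \ref{A1}. The uniqueness in Theorem \ref{mainb}(iii) refers to the smooth topology after re-scaling, and is not a classification of all coassociative currents near $Q[P]$.
\end{rem}

\subsection{Motivation for the Proof}

\noindent{\it 1.2.1. Families of two-dimensional models}
\smallskip

The strategy comes from Parker's construction \cite{Parker} of Seiberg-Witten solutions concentrating along the singular set of a $\Z_2$-harmonic spinor. Parker first replaces the singular limit by a family of two-dimensional model solutions on the normal planes, which become independent of $\e$ after re-scaling. He linearizes only after this de-singularization. The linearization still degenerates as $\e\to0$. He controls it by an integration by parts whose cross-terms are comparatively small, together with an estimate on each normal slice.

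For a $\Z_2$-harmonic form with leading term $\Re(c(\zeta)z^{1/2}d\zeta\wedge dz)$, the two-dimensional models are the complex parabolas $w^2=\e^2c(\zeta)^2z$, parameterized by $\zeta\in\mathcal Z$. Here $w$ is a fiber coordinate on $\Lambda^+P$. Dilating the fibers removes $\e$, and the parabolas become, to leading order, slices of the fixed smooth manifold $M$. Translating a parabola changes the form by a multiple of $z^{-1/2}$. This is the analogue of the slowly decaying kernel of Parker's normal operator, but on $M$ it is a smooth normal vector field. Motion of the branch set therefore needs no separate treatment.

\medskip
\noindent{\it 1.2.2. A degenerating conformal structure}
\smallskip

At the flat model $z=w^2$, the re-scaled linearization sends a normal field $(a,b)\in\C\oplus\R$ to the exterior derivative of
$$\Re(a\,dw\wedge d\zeta)+\tfrac i2\,b\left(d\zeta\wedge d\bar\zeta+(4|w|^2+\e^2)\,dw\wedge d\bar w\right).$$
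These are the self-dual forms of a conformal structure that degenerates at $w=\e=0$, where ellipticity is lost. Integration by parts controls all first derivatives of $a$, but only some of those of $b$. The decisive point is that $b$ is a single {\it real} function. Each uncontrolled cross-term is then quadratic in $b$ with an odd total number of derivatives, and such a term is a divergence up to lower order. This gives estimates that lose derivatives but are uniform in $\e$, and that do not depend on the shape of the branch set. The Nash-Moser theorem then applies across $\e=0$.

\medskip
\noindent{\it 1.2.3. Relation to other work}
\smallskip

He's proof \cite{He} builds approximate solutions by moving the branch set, and corrects them with estimates that depend on $\e$. The deformation theory of $\Z_2$-harmonic objects with smooth branch set is developed in \cite{Takahashi,DonMulti,ParkerDef,HPW}. Using the values of a multivalued solution as coordinates is a partial Legendre transform. Li-Parise-Zhang \cite{LPZ}, following earlier work on free boundaries, use this transform and the resulting operators of Grushin type to prove regularity of branch sets. Compactness estimates and elliptic regularization are due to Kohn-Nirenberg \cite{KN}, and Definition \ref{finitetype} is a condition of the kind studied by Oleinik-Radkevich \cite{OR}. The use of the wedge product to estimate closed 2-forms in a positive subbundle goes back at least to \cite{DS,DonTwo}.

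\subsection{Outline}

Section \ref{sec2} re-scales the coassociative equation and introduces the relevant class of linear operators. Section \ref{sec3} studies the two-dimensional slices of the graph and shows that the linearization at a regular form belongs to this class. Section \ref{sec4} proves the uniform invertibility of these operators, which is the main technical result. Section \ref{sec5} deduces Theorems \ref{main} and \ref{mainb} and Corollary \ref{metriccor}. Section \ref{sec6} contains the examples and the proof of Theorem \ref{mainc}. The Appendix proves Corollary \ref{Z2cor}.

\section{The Re-scaled Equation}\label{sec2}

We use one fact from the linear algebra of $G_2$ \cite{HL,McLean}.

\begin{lm}\label{linalg}
Let $\ph$ be a $G_2$ 3-form on $\R^7$ that vanishes on a 4-plane $H$. Then $v\mapsto\iota_v\ph|_H$ is an isomorphism from $\R^7/H$ to a 3-dimensional subspace of $\Lambda^2H^*$ on which the wedge product is definite. \qed
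\end{lm}

\subsection{Dilating the Fibers}

Fix a disk bundle $B\subset\Lambda^+P$ whose interior contains $f(M)$, and let $\delta_\e$ denote fiberwise multiplication by $\e$. For small $\e\neq0$, define the {\bf re-scaled 3-form} on $B$ by
$$\ph_{\e,\tau}=\e^{-1}\delta_\e^*\exp^*\ph_\tau .$$
It is a closed $G_2$-structure, and $\exp(\e f')$ is coassociative for $\ph_\tau$ if and only if $f'$ is an immersion with $(f')^*\ph_{\e,\tau}=0$. Let $\lambda_\tau$ be the 2-form on $B$ whose value at $v$ is $\pi^*(\iota_v\ph_\tau|_P)$. This is the tautological form for the metric induced by $\ph_\tau$, and $\lambda_0=\lambda$.

\begin{lm}\label{rescale}
The forms $\ph_{\e,\tau}$ extend smoothly to $\e=0$, where $\ph_{0,\tau}=d\lambda_\tau$. They are exact on $B$.
\end{lm}

\begin{proof}
In base and fiber coordinates $(x,y)$, write $\exp^*\ph_\tau=\sum c_{IJ}(x,y,\tau)\,dx^I\wedge dy^J$. The coefficients of $\ph_{\e,\tau}$ are $\e^{|J|-1}c_{IJ}(x,\e y,\tau)$. When $J$ is empty we have $c_{IJ}(x,0,\tau)=0$, so all coefficients are smooth in $\e$. Each $\ph_{\e,\tau}$ is closed and restricts to zero on $P$, hence is exact. The form $\ph_{0,\tau}$ is homogeneous of degree one under dilation. By Cartan's formula it equals $d(\iota_E\ph_{0,\tau})$, where $E=\sum y_i\del_{y_i}$. Only the terms with $|J|=1$ contribute to $\iota_E\ph_{0,\tau}$, and they give $\lambda_\tau$.
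\end{proof}

\subsection{Semi-Positive Bundle Maps}

Let $V=f^*T(\Lambda^+P)/TM$ be the normal bundle of $f$. Since $f^*d\lambda=0$, there is a well-defined bundle map
\begin{equation}\label{T0}
T_0:V\to\Lambda^2T^*M,\qquad T_0u=f^*(\iota_u\,d\lambda).
\end{equation}
The linearization of the equation $f^*d\lambda=0$ is $u\mapsto d(T_0u)$. We now isolate the properties of $T_0$ that the analysis requires.

Let $M$ be any closed oriented Riemannian 4-manifold and $V\to M$ any real vector bundle of rank 3. A bundle map $T:V\to\Lambda^2T^*M$ determines a symmetric form on $V$ by
$$\langle u,v\rangle_T\,\vol=Tu\wedge Tv .$$

\begin{defn}
The map $T$ is {\bf semi-positive} if at every point it is injective, and $\langle\cdot,\cdot\rangle_T$ is non-negative of rank at least 2. We then write $|u|_T^2=\langle u,u\rangle_T$.
\end{defn}

An {\bf adapted chart} for $T$ is an oriented coordinate ball $U$ with a trivialization $V=\R^2\oplus\R$, both extending past $\overline U$, such that $\langle\cdot,\cdot\rangle_T$ is positive definite on $\R^2$ over $\overline U$. In such a chart there is a unique smooth $\kappa:U\to\R^2$ for which $e=(-\kappa,1)$ is $T$-orthogonal to $\R^2$. Set
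$$\nu=Te,\qquad q=|e|_T^2\geq0 .$$
For $u=(a,b)$ we then have
\begin{equation}\label{splitting}
u=(a+\kappa b,0)+be,\qquad |u|_T^2\asymp|a+\kappa b|^2+qb^2,
\end{equation}
where $\asymp$ means that each side is bounded by a constant times the other. Given a 1-form $\theta$ on $U$, define a vector field $Y$ by requiring, for all functions $g$, that
\begin{equation}\label{Ydef}
(Yg)\,\vol=dg\wedge\nu\wedge\theta .
\end{equation}

\begin{defn}\label{finitetype}
A semi-positive map has {\bf finite type} if for each $x\in M$ there are an adapted chart containing $x$, a 1-form $\theta$, and an integer $m\geq0$ such that $(Y^mq)(x)\neq0$.
\end{defn}

\section{The Geometry of the Graph}\label{sec3}

This section proves Theorem \ref{main}(i) together with the following proposition.

\begin{prop}\label{geometry}
Let $f$ be a regular multivalued harmonic form. Then $M$ has an orientation for which the map $T_0$ in \eqref{T0} is semi-positive and has finite type.
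\end{prop}

\subsection{Local Forms}

At a point where $\varpi$ has rank 4, each normal vector $u$ has a unique vertical representative $Au\in\Lambda^+P$. A vertical vector $v$ satisfies $\iota_vd\lambda=\pi^*v$, so
\begin{equation}\label{rank4}
T_0u=\varpi^*(Au).
\end{equation}
Thus $T_0$ is injective there, and the wedge product is definite on its image.

Now let $x_0\in M$ be a critical point of $\varpi$, and let $H$ be the image of $d\varpi$ at $x_0$. The equation $f^*d\lambda=0$ shows that every vertical tangent vector, regarded as a 2-form, vanishes on $H$. A non-zero self-dual form is symplectic, so $\dim H\leq2$. By Assumption \ref{A2}, $\dim H=2$.

Choose oriented geodesic coordinates $(\zeta,z)\in\C^2$ at $\varpi(x_0)$ with $H=\{z=0\}$. Write the points of $\Lambda^+P$ as $h\,\omega+\Re(w\,\Theta)$ with $(h,w)\in\R\times\C$, using a frame for which
$$\omega=\tfrac i2(d\zeta\wedge d\bar\zeta+dz\wedge d\bar z)+O(|\zeta|^2+|z|^2),\qquad \Theta=d\zeta\wedge dz+O(|\zeta|^2+|z|^2).$$
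Then
\begin{equation}\label{dlambda}
d\lambda=dh\wedge\omega+\Re(dw\wedge\Theta)+h\,d\omega+\Re(w\,d\Theta).
\end{equation}
The self-dual forms vanishing on $H$ are those with $h=0$, so the vertical part of the tangent space at $x_0$ is the $w$-plane. It follows that $(\zeta,w)$ are coordinates on $M$ near $x_0=(0,w_0)$. The graph is given by smooth functions
$$z=z(\zeta,w),\quad h=h(\zeta,w),\qquad\text{with}\qquad dz=0,\quad d_wh=0\quad\text{at }x_0 .$$
Here $d_w$ is the derivative along the {\bf slices} $\{\zeta=\text{const}\}$.

Trivialize $V$ near $x_0$ by the $z$- and $h$-directions. By \eqref{dlambda},
\begin{equation}\label{T0point}
T_0(a,b)=\Re(a\,dw\wedge d\zeta)+\tfrac i2\,b\,d\zeta\wedge d\bar\zeta\qquad\text{at }x_0 .
\end{equation}
This map is injective, and the square of the right side is $2|a|^2$ times the coordinate volume form.

At every point of $M$, therefore, the quadratic form $T_0u\wedge T_0u$ is semi-definite of rank at least 2. Its non-zero values orient $M$, and this orientation is continuous because having non-zero square is an open condition. With this orientation $T_0$ is semi-positive. By \eqref{rank4}, the Jacobian $\mathcal J$ of $\varpi$ is non-negative.

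\subsection{The Slices}

The next lemma shows that the slices behave like the two-dimensional holomorphic models.

\begin{lm}\label{slicelemma}
In a neighborhood of $x_0$, the following hold.
\begin{enumerate}
\item[(A)] The pullback by $\varpi$ of a 3-form of unit norm is $O(|d_wz|)$.
\item[(B)] $|z_{\bar w}|\leq\frac12|z_w|$. Consequently $\mathcal J\asymp|d_wz|^2$.
\item[(C)] $h_{w\bar w}(x_0)=0$.
\end{enumerate}
\end{lm}

\begin{proof}
Modulo $d_wz$, the pullback of any 1-form lies in the span of $d\zeta$ and $d\bar\zeta$. This gives (A).

Let $\rho$ be the distance to $x_0$ in $M$. Then $\zeta$, $z$, $dz$, and the coefficients of $d\omega$ and $d\Theta$ are all $O(\rho)$. Pull back \eqref{dlambda} and take the coefficient of $dw\wedge d\zeta\wedge d\bar w$. The term $\Re(dw\wedge d\zeta\wedge dz)$ contributes $\frac12z_{\bar w}$, and $dh\wedge d\zeta\wedge d\bar\zeta$ contributes nothing. In each remaining term, at least one of $dw,d\bar w$ must be supplied by $dz$ or $d\bar z$, and there is a further factor of size $O(\rho)$. Hence
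\begin{equation}\label{CR}
|z_{\bar w}|\leq C\rho\,|d_wz|=O(\rho^2).
\end{equation}
Since $\mathcal J\asymp\big||z_w|^2-|z_{\bar w}|^2\big|$, this proves (B).

By (A), the coefficient of $dw\wedge d\zeta\wedge d\bar\zeta$ gives $ih_w+z_{\bar\zeta}=O(\rho^2)$. Differentiating at $x_0$ and using \eqref{CR}, we find $ih_{w\bar w}=-z_{\bar w\bar\zeta}=0$ there.
\end{proof}

A smooth map $g$ from a disk to $\C$ with $|g_{\bar w}|\leq\frac12|g_w|$ is the composition of a quasiconformal homeomorphism with a holomorphic function, and the inverse of a quasiconformal homeomorphism is locally H\"older continuous \cite[Chapters 3 and 5]{AIM}. By (B), either $z(0,\cdot)$ vanishes identically near $w_0$, or there are $c,N>0$ such that
\begin{equation}\label{holder}
|z(0,w)|\geq c\,|w-w_0|^N\qquad\text{near }w_0 .
\end{equation}

\begin{lm}\label{finitefibers}
The bound \eqref{holder} holds at every critical point. The fibers of $\varpi$ are finite, and $\mathcal J>0$ on a dense set.
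\end{lm}

\begin{proof}
Let $\Sigma$ be the set of non-isolated points in some fiber of $\varpi$. It is compact and consists of critical points. Near $x_0\in\Sigma$ the fiber is $\{\zeta=0,\ z(0,w)=0\}$. The bound \eqref{holder} cannot hold at $x_0$, so the fiber coincides there with the slice $\{\zeta=0\}$. Hence $\Sigma$ is a closed surface, which $f$ immerses in a single fiber of $\Lambda^+P$.

Near $x_0$ this surface is the graph of $h(0,\cdot)$ over its tangent plane, and Lemma \ref{slicelemma}(C) says that its mean curvature vanishes at $x_0$. There are no closed minimal surfaces in $\R^3$, so $\Sigma$ is empty. This proves the first two claims. If $\mathcal J$ vanished on an open set, then so would $d_wz$ by Lemma \ref{slicelemma}(B), and some fiber would be infinite.
\end{proof}

This completes the proof of Theorem \ref{main}(i).

\subsection{Finite Type}

\begin{proof}[Proof of Proposition \ref{geometry}]
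It remains to verify Definition \ref{finitetype}. Where $\varpi$ has rank 4, take $m=0$. Near a critical point $x_0$, use the chart above, which is adapted by \eqref{T0point}, and take $\theta=d(\Im w)$. At $x_0$ we have $\nu=\frac i2d\zeta\wedge d\bar\zeta$, so $Y(x_0)$ is a non-zero vector tangent to the slice.

Consider a nearby point where $\mathcal J>0$. The map $A^{-1}$ is the projection from the vertical space to $V$. Its determinant and $\mathcal J$ both measure the volume spanned by the vertical space and the tangent space of the graph, so $|\det A|\asymp\mathcal J^{-1}$. By \eqref{rank4},
$$|u|_{T_0}^2=\mathcal J\,|Au|^2 .$$
The determinant of this quadratic form is comparable to $\mathcal J^3\mathcal J^{-2}=\mathcal J$. By \eqref{splitting} it is also comparable to $q$. Thus $q\asymp\mathcal J$, and $|Ae|^2=q/\mathcal J$ is bounded.

For a smooth function $g$ on $P$, Lemma \ref{slicelemma}(A) and (B) now give
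\begin{equation}\label{Ysmall}
Y(g\circ\varpi)\,\vol=\varpi^*(dg\wedge Ae)\wedge\theta=O(|d_wz|)=O(\sqrt q).
\end{equation}
The resulting bound $|Y(g\circ\varpi)|\leq C\sqrt q$ holds on a whole neighborhood of $x_0$, by density.

Suppose that $(Y^mq)(x_0)=0$ for all $m$, and let $(\zeta(t),w(t))$ be the integral curve of $Y$ through $x_0$. Along this curve $q$ vanishes to infinite order at $t=0$. By \eqref{Ysmall}, so do $\zeta(t)$ and $z(\zeta(t),w(t))$, and therefore so does $z(0,w(t))$. Since $|w(t)-w_0|\asymp|t|$, this contradicts \eqref{holder}.
\end{proof}

\section{The Linearization}\label{sec4}

In this section $M$ is any closed oriented Riemannian 4-manifold, $V$ is a rank 3 bundle with a metric and a connection, and $T_0$ is any semi-positive map of finite type. We write $\|\cdot\|_k$ for the $L^{k,2}$-norm. Let $\Pi$ be the $L^2$-projection from 2-forms to the space $\mathcal H^+$ of self-dual harmonic forms of the fixed metric on $M$. For a smooth bundle map $T$, define
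$$\mathcal L_T:\Gamma(V)\longrightarrow d\Omega^2(M)\oplus\mathcal H^+,\qquad\mathcal L_Tu=\big(d(Tu),\ \Pi(T_0u)\big).$$

\begin{thm}{\bf (Uniform Invertibility)}\label{invertible}
There are an integer $r$ and a $C^r$-open neighborhood $\mathcal U$ of $T_0$ with the following property. For every semi-positive $T\in\mathcal U$, the operator $\mathcal L_T$ is a bijection on smooth sections, and for every $k\geq1$
\begin{equation}\label{tame}
\|u\|_k\leq C_k\big(\|\mathcal L_Tu\|_{k+1}+\|T\|_{C^{k+2}}\|\mathcal L_Tu\|_2\big).
\end{equation}
The constants $C_k$ do not depend on $T$.
\end{thm}

Cover $M$ by finitely many adapted charts $U$ for $T_0$, on each of which some $|Y^mq|$ has a positive lower bound. Choose cut-off functions $\chi\in C_c^\infty(U)$ with $\sum\chi^2=1$. Let $m_0\geq1$ be an upper bound for the integers $m$, and set $r=m_0+3$. The quantities $\kappa,\nu,q,Y$ are smooth pointwise functions of $T$. If $\mathcal U$ is small, then the same charts are adapted, with uniform bounds, for all semi-positive $T\in\mathcal U$.

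From now on $T$ is such a map and $k\geq1$. The symbol $\lesssim$ denotes an inequality whose constant may depend on $k$ but not on $T$ or $u$. Define
\begin{align*}
\mathcal E_k(u)^2&=\int_M|\nabla^{k+1}u|_T^2\,\vol+\|u\|_k^2,\\
\mathcal N_k(u)&=\|d(Tu)\|_{k+1}+\|u\|_k+\|T\|_{C^{k+2}}\|u\|_0 .
\end{align*}
In a chart, write $u=(a,b)$. For a multi-index $I$ put $A^I=\del^Ia+\kappa\,\del^Ib$, so that
\begin{equation}\label{decomp}
\del^Iu=(A^I,0)+(\del^Ib)\,e .
\end{equation}
Coordinate and covariant derivatives differ by terms of lower order, and $\del_jA^J=A^{J+j}+(\del_j\kappa)\del^Jb$. Hence \eqref{splitting} gives
\begin{equation}\label{controlled}
\|A^I\|_{L^2(U)}+\|\sqrt q\,\del^Ib\|_{L^2(U)}+\|A^J\|_{L^{1,2}(U)}\lesssim\mathcal E_k(u)\qquad\text{for }|I|=k+1,\ |J|=k .
\end{equation}

\subsection{Cross-Terms}

Although $\mathcal E_k$ does not control all derivatives of order $k+1$, it controls every cross-term in which they occur.

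\begin{lm}\label{cross}
Let $\mathfrak B$ be a smooth field of bilinear forms on $V$ with compact support in $U$. If $|I|=k+1$ and $|J|=k$, then
$$\Big|\int_U\mathfrak B(\del^Iu,\del^Ju)\,dx\Big|\lesssim\|\mathfrak B\|_{C^1}\,\mathcal E_k(u)\,\|u\|_k .$$
\end{lm}

\begin{proof}
Substitute \eqref{decomp} in both arguments. The terms containing $A^I$ are bounded by \eqref{controlled}. In the term that pairs $\del^Ib$ with $A^J$, move one derivative off $b$ and apply \eqref{controlled} again. What remains is $\int c\,\del^Ib\,\del^Jb\,dx$, where $c=\mathfrak B(e,e)$.

List the $2k+1$ partial derivatives in this expression as $D_j$, $j\in\Z/(2k+1)$, beginning with those in $I$. Set
$$S_j=\int_Uc\,(D_j\cdots D_{j+k}\,b)\,(D_{j+k+1}\cdots D_{j+2k}\,b)\,dx,$$
so that the term in question is $S_0$. Integrating by parts with $D_{j+k}$ gives
$$|S_j+S_{j+k}|\lesssim\|c\|_{C^1}\|u\|_k^2 .$$
Apply this $2k+1$ times. The index returns to its initial value after an odd number of sign changes, so $|2S_0|\lesssim\|c\|_{C^1}\|u\|_k^2$.
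\end{proof}

\subsection{Integration by Parts}

For a compactly supported 2-form $\beta$ on Euclidean $\R^4$, the identities $\nabla^*\nabla=d^*d+dd^*$ and $d^*=-\star d\,\star$ give the Weitzenb\"ock formula
\begin{equation}\label{weitz}
\sum_j\int\del_j\beta\wedge\del_j\beta=\langle\nabla\beta,\nabla\!\star\!\beta\rangle_{L^2}=2\,\langle d\beta,d\!\star\!\beta\rangle_{L^2}.
\end{equation}

\begin{lm}\label{energy}
One has $\mathcal E_k(u)\lesssim\mathcal N_k(u)$. In each chart, one also has $\|Y\del^Jb\|_{L^2(U)}\lesssim\mathcal N_k(u)$ for $|J|=k$.
\end{lm}

\begin{proof}
Let $|J|=k$. The Leibniz rule gives
\begin{equation}\label{leibniz}
d(T\del^Ju)=\del^Jd(Tu)+\sum_{|K|=k}c_K\,\del^Ku+R_J .
\end{equation}
The $c_K$ are linear in the first derivatives of $T$. The remainder $R_J$ is a sum of products of $i$ derivatives of $T$ with $k+1-i$ derivatives of $u$, where $i\geq2$. By interpolation,
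$$\|R_J\|_{L^{1,2}(U)}\lesssim\sum_{l=0}^k\|T\|_{C^{l+2}}\|u\|_{k-l}\lesssim\|T\|_{C^2}\|u\|_k+\|T\|_{C^{k+2}}\|u\|_0\lesssim\mathcal N_k(u).$$

Apply \eqref{weitz} to $\beta=\chi T\del^Ju$. The left side is
$$\sum_j\int\chi^2|\del_j\del^Ju|_T^2\,\vol+2\sum_j\int\chi T\del_j\del^Ju\wedge\del_j(\chi T)\del^Ju+O(\|u\|_k^2),$$
and Lemma \ref{cross} bounds the middle term by a constant times $\mathcal E_k(u)\|u\|_k$.

For the right side, \eqref{leibniz} gives
$$d\beta=\chi\big(\del^Jd(Tu)+R_J\big)+\sum_{|K|=k}c'_K\,\del^Ku,$$
where the $c_K'$ have compact support and are bounded in $C^1$. The first summand has $L^{1,2}$-norm $\lesssim\mathcal N_k(u)$. After one integration by parts, its pairing with $d\star\beta$ is $\lesssim\mathcal N_k(u)\|u\|_k$. By Lemma \ref{cross}, the pairing of the second summand with $d\star\beta$ is $\lesssim\mathcal E_k(u)\|u\|_k$. Summing over $J$ and over the charts,
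$$\mathcal E_k(u)^2\lesssim\big(\mathcal E_k(u)+\mathcal N_k(u)\big)\|u\|_k .$$
Since $\|u\|_k\leq\mathcal N_k(u)$, the first claim follows.

For the second claim, \eqref{decomp} gives
$$d(\del^Jb)\wedge\nu=d(T\del^Ju)-d\big(T(A^J,0)\big)-(\del^Jb)\,d\nu .$$
The right side has $L^2$-norm $\lesssim\mathcal N_k(u)$ by \eqref{leibniz}, \eqref{controlled} and the first claim. Now wedge with $\theta$ and use \eqref{Ydef}.
\end{proof}

\subsection{The Estimate Across the Degenerate Set}

A bound on the derivative along $Y$ prevents a function from concentrating where $q$ is small. This is proved on each flow line and then integrated.

\begin{lm}\label{noconc}
For $g\in C^\infty(\overline U)$ and all sufficiently small $\eta>0$,
$$\int_{\{q<\eta\}}\chi^2g^2\,dx\lesssim\eta^{1/m_0}\int_U\big(g^2+(Yg)^2\big)\,dx .$$
In particular, $\langle\cdot,\cdot\rangle_T$ is positive definite almost everywhere.
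\end{lm}

\begin{proof}
If $m=0$ in the chart, then $\{q<\eta\}$ is empty for small $\eta$. Suppose $m\geq1$, and let $\Phi_t$ be the flow of $Y$. There is a uniform $t_0>0$ such that flow lines starting in $\operatorname{supp}\chi$ remain in $U$ for $|t|\leq2t_0$, and the Jacobians of the flow are bounded above and below. Let $U'$ be the union of the sets $\Phi_t(\operatorname{supp}\chi)$ over $|t|\leq t_0$.

Fix $x\in U'$. The $m$-th derivative of $t\mapsto q(\Phi_tx)$ is bounded away from zero on $[-t_0,t_0]$. By the one-variable sublevel set estimate \cite{CCW}, the set where this function is less than $\eta$ has length $\lesssim\eta^{1/m}\leq\eta^{1/m_0}$. The embedding $L^{1,2}\subset C^0$ on the interval therefore gives
$$\int_{-t_0}^{t_0}\big(\mathbf 1_{\{q<\eta\}}\,g^2\big)(\Phi_tx)\,dt\lesssim\eta^{1/m_0}\int_{-t_0}^{t_0}\big(g^2+(Yg)^2\big)(\Phi_tx)\,dt .$$
Integrate over $x\in U'$ and change variables by $\Phi_t$. Since $\operatorname{supp}\chi\subset\Phi_t(U')\subset U$, the inequality follows. For the last statement, take $g=1$ and let $\eta\to0$.
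\end{proof}

\subsection{Invertibility}

\begin{proof}[Proof of Theorem \ref{invertible}]
There are three steps.

\medskip
\noindent{\bf Step 1: A priori estimate.} Let $|J|=k$, and write $\del^J=\del_j\del^{J'}$. Integrating by parts and using \eqref{controlled},
$$\int\chi^2q\,(\del^Jb)^2\,dx=-\int\del^{J'}b\ \del_j(\chi^2q\,\del^Jb)\,dx\lesssim\|u\|_{k-1}\,\mathcal E_k(u).$$
Similarly, writing one factor of $A^J$ as $\del_j\del^{J'}a+\kappa\,\del_j\del^{J'}b$ gives
$$\int\chi^2|A^J|^2\,dx\lesssim\|u\|_{k-1}\,\mathcal E_k(u).$$
Estimate $\del^Jb$ by the first inequality on $\{q\geq\eta\}$, and by Lemma \ref{noconc} on $\{q<\eta\}$. Together with Lemma \ref{energy}, this gives
$$\|u\|_k^2\lesssim\eta^{-1}\|u\|_{k-1}\,\mathcal N_k(u)+\eta^{1/m_0}\mathcal N_k(u)^2\lesssim\eta^{1/m_0}\mathcal N_k(u)^2+\eta^{-3}\|u\|_{k-1}^2 .$$
Choose $\eta$, depending on $k$ but not on $T$, so small that the term $\|u\|_k$ in $\mathcal N_k(u)$ can be absorbed on the left. Interpolating $\|u\|_{k-1}$ between $\|u\|_k$ and $\|u\|_0$ then gives
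\begin{equation}\label{apriori}
\|u\|_k\lesssim\|d(Tu)\|_{k+1}+\|T\|_{C^{k+2}}\|u\|_0 .
\end{equation}

\medskip
\noindent{\bf Step 2: Injectivity.} We claim that $\|u\|_1\lesssim\|\mathcal L_Tu\|_2$ after shrinking $\mathcal U$. If not, there are semi-positive $T_i\to T_0$ in $C^r$ and sections $u_i$ with $\|u_i\|_1=1$ and $\|\mathcal L_{T_i}u_i\|_2\to0$. By \eqref{apriori} with $k=1$, the norms $\|u_i\|_0$ are bounded below for large $i$. A subsequence therefore converges in $L^2$ to some $u\neq0$ with $d(T_0u)=0$ and $\Pi(T_0u)=0$.

By the Hodge decomposition, $T_0u$ is the sum of an exact form and an anti-self-dual harmonic form. Hence
$$\int_M|u|_{T_0}^2\,\vol=\int_MT_0u\wedge T_0u\leq0 .$$
Lemma \ref{noconc} forces $u=0$, a contradiction. The claim and \eqref{apriori} imply \eqref{tame}.

\medskip
\noindent{\bf Step 3: Surjectivity.} Split $T=T^++T^-$ into self-dual and anti-self-dual parts for the fixed metric, and put $T_s=T^++(1-s)T^-$ for small $s>0$. For $u\neq0$ we have $Tu\neq0$ and $|T^+u|\geq|T^-u|$. So $\langle\cdot,\cdot\rangle_{T_s}$ is positive definite, and $T_s(V)$ is the bundle of self-dual forms of some Riemannian metric on $M$.

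By Hodge theory for that metric, $u\mapsto d(T_su)$ maps onto $d\Omega^2(M)$ and has kernel of dimension $b^+(M)$. For small $s$ we have $T_s\in\mathcal U$, so $\Pi T_0$ is injective on this kernel by Step 2. Since $\dim\mathcal H^+=b^+(M)$, the operator $\mathcal L_{T_s}$ is bijective. Given smooth data $y$, the solutions of $\mathcal L_{T_s}u_s=y$ are bounded in every $L^{k,2}$ by \eqref{tame}. As $s\to0$, a subsequence converges in $C^\infty$ to a solution of $\mathcal L_Tu=y$.
\end{proof}

\section{The Implicit Function Theorem}\label{sec5}

We use two results of Hamilton \cite[Theorems II.3.1.1 and III.3.3.1]{Hamilton}.

\begin{thm}{\bf (Nash-Moser)}\label{NM}
Let $\mathbf F,\mathbf G,\mathbf H$ be tame Fr\'echet spaces.
\begin{enumerate}
\item[(A)] If a smooth tame family of invertible linear maps has a family of inverses that is continuous and tame, then the family of inverses is smooth tame.
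\item[(B)] Let $\mathcal A$ be a smooth tame map from a neighborhood of $0\in\mathbf F\times\mathbf G$ to $\mathbf H$ with $\mathcal A(0,0)=0$. Suppose that there are smooth tame maps $\mathcal V(x,u)y$, linear in $y$, and $\mathcal Q(x,u)\{y',y\}$, bilinear in $(y',y)$, such that
$$D_u\mathcal A(x,u)\,\mathcal V(x,u)y=y+\mathcal Q(x,u)\{\mathcal A(x,u),y\}\qquad\text{for all }y\in\mathbf H .$$
Then there is a smooth tame map $x\mapsto u(x)$, defined near $0$, with $\mathcal A(x,u(x))=0$. \qed
\end{enumerate}
\end{thm}

The error term $\mathcal Q$ is needed because the linearization is known to be semi-positive only at exact solutions.

\begin{proof}[Proof of Theorem \ref{mainb}]
Orient $M$ as in Proposition \ref{geometry}, and write $p=(\e,\tau)$.

\medskip
\noindent{\bf Step 1: The equation.} Extend $f$ to a local diffeomorphism $\Xi$ from a neighborhood of the zero section of $V$ into $B$, inducing the identity on normal bundles. Every map $C^\infty$-close to $f$ is, after a unique reparameterization near the identity, of the form $\Xi\circ u$ for a small $u\in\Gamma(V)$. Define
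$$F(p,u)=u^*\Xi^*\ph_{\e,\tau},\qquad\mathcal A(p,\xi,u)=\big(F(p,u),\ \Pi(T_0u)-\xi\big),$$
where $\xi\in\mathcal H^+\cong\R^{b^+(M)}$. By Lemma \ref{rescale}, $F$ takes values in $d\Omega^2(M)$, which is a tame direct summand of $\Omega^3(M)$ by the Hodge decomposition. Moreover, $F(p,u)=\mathsf F(p,j^1u)$ is a smooth pointwise function of $p$ and the 1-jet of $u$. Hence $\mathcal A$ is a smooth tame map, and it vanishes at the origin.

Since $\ph_{\e,\tau}$ is closed, Cartan's formula gives
$$D_uF(p,u)\,v=d\big(\mathsf T(p,j^1u)\,v\big),\qquad\text{where}\qquad\mathsf T(p,j^1u)\,v=u^*(\iota_v\,\Xi^*\ph_{\e,\tau}).$$
Here $v$ is regarded as a vertical vector on $V$, and $\mathsf T(0,0)=T_0$.

\medskip
\noindent{\bf Step 2: Restoring semi-positivity.} At the origin, the derivative of $\mathsf F$ with respect to the first-order part of the jet is the map
$$T^*M\otimes V\to\Lambda^3T^*M,\qquad\theta\otimes v\mapsto\theta\wedge T_0v .$$
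It is surjective, because at each point some $T_0v$ is a non-degenerate 2-form. Let $\sigma$ be a smooth right inverse. By the finite-dimensional implicit function theorem, for small $p$ and each small jet $j$ there is a unique small $\gamma(p,j)\in\Lambda^3T^*M$ with $\mathsf F(p,j+\sigma\gamma)=0$, and $\gamma$ is smooth. Set
$$\widetilde{\mathsf T}(p,j)=\mathsf T(p,j+\sigma\gamma(p,j)).$$
The fundamental theorem of calculus gives
$$\gamma=-\Big(\int_0^1D_j\mathsf F(p,j+t\sigma\gamma)\,\sigma\,dt\Big)^{-1}\mathsf F(p,j).$$
Applying it once more, to $\mathsf T$, yields a smooth family of linear maps $\mathsf R(p,j)$ with
\begin{equation}\label{quaderror}
\mathsf T(p,j)-\widetilde{\mathsf T}(p,j)=\mathsf R(p,j)[\mathsf F(p,j)] .
\end{equation}

We claim that $\widetilde{\mathsf T}(p,j)$ is semi-positive for all small $(p,j)$. Being close to $T_0$, it is injective and its quadratic form has at least two positive eigenvalues. If $\e\neq0$, the jet $j+\sigma\gamma$ describes a 4-plane on which the $G_2$-form $\Xi^*\ph_{\e,\tau}$ vanishes. By Lemma \ref{linalg} the quadratic form is then definite, hence positive definite. The case $\e=0$ follows by continuity.

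\medskip
\noindent{\bf Step 3: Uniqueness.} Suppose that $u$ and $u+v$ both solve $\mathcal A(p,\xi,\cdot)=0$, and that $p$, $\|u\|_{C^{r+7}}$ and $\|v\|_{C^{r+7}}$ are small. By \eqref{quaderror}, the map $T=\mathsf T(p,j^1u)$ is semi-positive, and it lies in $\mathcal U$. Taylor's theorem shows that $\mathcal L_Tv$ is a quadratic expression in $j^1v$ whose coefficients are bounded in $C^5$. Then \eqref{tame} and the embedding $L^{4,2}\subset C^1$ give
$$\|v\|_4\leq C\|\mathcal L_Tv\|_5\leq C\|v\|_{C^1}\|v\|_6\leq C\|v\|_4\|v\|_6 .$$
So $v=0$. We restrict $\mathcal A$ to a neighborhood of the origin on which this argument applies.

\medskip
\noindent{\bf Step 4: Existence.} For small $(p,u)$, Theorem \ref{invertible} applies to $\widetilde T=\widetilde{\mathsf T}(p,j^1u)$. Let $\mathcal V(p,u)=\mathcal L_{\widetilde T}^{-1}$. The map $(p,u)\mapsto\widetilde T$ is a non-linear differential operator, so \eqref{tame} is a tame estimate for $\mathcal V$. The same estimate and the identity
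$$\mathcal L_T^{-1}-\mathcal L_{T'}^{-1}=\mathcal L_T^{-1}(\mathcal L_{T'}-\mathcal L_T)\mathcal L_{T'}^{-1}$$
show that $\mathcal V$ is continuous. It is therefore smooth tame by Theorem \ref{NM}(A). By \eqref{quaderror},
$$D_u\mathcal A\ \mathcal Vy=y+\Big(d\big(\mathsf R(p,j^1u)[F(p,u)]\,\mathcal Vy\big),\ 0\Big).$$
The last term is a smooth tame bilinear expression in $\mathcal A(p,\xi,u)$ and $y$. Theorem \ref{NM}(B) now provides a smooth family of solutions $u(p,\xi)$, and $u(0,0)=0$ by Step 3.

Put $f_{\e,\tau,\xi}=\Xi\circ u(p,\xi)$. Assumptions \ref{A1} and \ref{A2} are $C^1$-open, so (i) and (ii) follow from Lemma \ref{rescale}. Part (iii) follows from Step 3, with $\xi=\Pi(T_0u)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (i) was proved in Section \ref{sec3}. For (ii), take the constant family $\ph_\tau=\ph$ and set $f_\e=f_{\e,0,0}$. Embeddings are $C^1$-open, and $\exp\circ\,\delta_\e$ embeds $B$ for small $\e\neq0$, which gives the statement about embeddings. The maps $\exp(\e f_\e)$ are smooth in $\e$ and equal $\varpi$ at $\e=0$. Since $\varpi_*[M]=Q[P]$, this proves (iii).
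\end{proof}

\begin{proof}[Proof of Corollary \ref{metriccor}]
On the bundle of $g_\tau$-self-dual forms, let $\mu_\tau$ be the contraction of the Euler field with the fiberwise volume form, extended to the total space using the Levi-Civita connection. Along the zero section, $d\mu_\tau$ is three times the fiberwise volume form. For one choice of sign, $d\lambda_\tau\pm d\mu_\tau$ is therefore a $G_2$-form along the zero section (cf.\ \cite{BS}), and hence on a neighborhood of it. It is closed, it vanishes on $P$, and its contraction with a vertical vector $v$ restricts to $v$ on $P$. Identify these bundles for different $\tau$ by orthogonal projection, and apply Theorem \ref{mainb} with $\e=0$.
\end{proof}

\section{Examples}\label{sec6}

\subsection{Spectral Covers}

\begin{eg}\label{spectral}
Let $S$ be a compact connected K\"ahler surface, and let $a_i\in H^0(S,K_S^i)$. Suppose that
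$$M=\{y\in K_S\ |\ y^Q+a_1y^{Q-1}+\dots+a_Q=0\}$$
is cut out transversely. The map $y\mapsto\Re y$ embeds $K_S$ in $\Lambda^+S$, and pulls $d\lambda$ back to the real part of a holomorphic 3-form. This vanishes on the complex surface $M$. Assumption \ref{A2} holds because the fibers of $K_S$ have real dimension 2. So $M$ is an embedded regular multivalued harmonic form of degree $Q$. When $Q=3$ and $a_1=0$, the branch curve has a cusp at each transverse common zero of $a_2$ and $a_3$.
\end{eg}

\begin{eg}\label{rigid}
Let $C$ be the genus 2 curve $y^2=p_6(x)$, and let $\mathfrak q=p_2(x)\,dx^2/y^2$. Here $p_6$ and $p_2$ are real polynomials of degrees 6 and 2 whose product has simple roots, so $\mathfrak q$ has simple zeros. Let $j$ be the hyperelliptic involution and $c$ the complex conjugation of $C$. Give $S=(\C/\Z[i])\times C$ the product of the flat and hyperbolic metrics. The maps
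$$(\zeta,x)\mapsto(\zeta+\tfrac i2,\,jx),\qquad(\zeta,x)\mapsto(\bar\zeta+\tfrac12,\,cx)$$
generate a free action of $\Z_2\times\Z_2$ by orientation-preserving isometries. The first acts by $-1$ on holomorphic 2-forms, and the second reverses the K\"ahler form. The quotient $P$ therefore has $b^+(P)=0$.

The graph of $\pm\Re(d\zeta\wedge\sqrt{\mathfrak q})$ is invariant, and descends to an embedded regular form on $P$. By Corollary \ref{metriccor}, it persists along any deformation of the metric. With the closed $G_2$-structures used in the proof of that corollary, $P$ is a rigid coassociative, and yet $2[P]$ is a limit of embedded coassociatives.
\end{eg}

\subsection{Compact Manifolds with Holonomy $G_2$}\label{joycesection}

Give $T^7=\R^7/\Z^7$ the flat $G_2$-structure
$$\ph_{\mathrm{flat}}=dx_{123}+dx_{145}+dx_{167}+dx_{246}-dx_{257}-dx_{347}-dx_{356}.$$
Let $\Gamma\cong\Z_2^3$ be the group generated by
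\begin{align*}
\sigma_1(x)&=(x_1,x_2,x_3,-x_4,-x_5,-x_6,-x_7),\\
\sigma_2(x)&=(x_1,-x_2,-x_3,x_4,x_5,\tfrac12-x_6,-x_7),\\
\sigma_3(x)&=(-x_1,x_2,-x_3,x_4,\tfrac12-x_5,x_6,\tfrac12-x_7).
\end{align*}
Joyce constructs a resolution $X$ of $T^7/\Gamma$ which carries, for small $t>0$, torsion-free $G_2$-structures $\widetilde\ph_t$ with holonomy $G_2$ (see \cite{Joyce96} and \cite[Chapter 11 and \S12.2]{Joyce00}). We need the following features of his construction. Outside a small fixed neighborhood of the singular set, the difference $\psi_t=\widetilde\ph_t-\ph_{\mathrm{flat}}$ is exact, tends to zero in $C^0$, and satisfies
$$d\psi_t=0,\qquad d^*\psi_t=\star\,dG(\psi_t).$$
Here $G$ is a fixed smooth pointwise map that vanishes to second order at zero. The right side is $O(|\psi_t||\nabla\psi_t|)$, so it can be absorbed in the interior $L^p$ estimates for $d+d^*$. Bootstrapping then shows that $\psi_t\to0$ in $C^\infty_{loc}$ on this region.

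\begin{proof}[Proof of Theorem \ref{mainc}]
We construct the degeneration in the flat region and then deform it.

\medskip
\noindent{\bf Step 1: The flat configuration.} The stabilizer of the 6-torus $\{x_7=\frac18\}$ is generated by
$$\sigma_1\sigma_2(x)=(x_1,-x_2,-x_3,-x_4,-x_5,x_6-\tfrac12,x_7),$$
which acts freely. The quotient $W$ is embedded in $T^7/\Gamma$. The singular set lies in $\{x_7\in\frac14\Z\}$, so $W$ is contained in the flat region above. In the coordinates $z_1=x_1+ix_6$, $z_2=x_2-ix_5$, $z_3=x_3-ix_4$ we have
$$\ph_{\mathrm{flat}}=dx_7\wedge\omega+\Re(dz_1\wedge dz_2\wedge dz_3),$$
where $\omega$ is the standard K\"ahler form. Thus $W$ is a free quotient of an abelian threefold. It is projective and has trivial canonical bundle.

Let $S\subset W$ be a smooth very ample divisor. It is connected and coassociative, and $K_S$ is very ample by adjunction. Choose $a\in H^0(S,K_S^Q)$ vanishing transversely along a non-empty curve, and let $M=\{y^Q=a\}\subset K_S$. This surface is smooth, and it is connected because it is totally ramified over that curve. By Example \ref{spectral} it is an embedded regular multivalued harmonic form on $S$.

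The total space of $K_S$ has trivial canonical bundle, so $K_M=\varpi^*K_S^Q$. Therefore
$$(2\chi+3\,\mathrm{sign})(M)=K_M^2=Q^3K_S^2\neq Q\,(2\chi+3\,\mathrm{sign})(S).$$
In particular, no map $M\to S$ of degree $Q$ is a local diffeomorphism.

\medskip
\noindent{\bf Step 2: Deformation.} Suppose that the theorem fails along a sequence $t_j\to0$. After passing to a subsequence, $\|\psi_{t_j}\|_{C^j}\leq2^{-j^2}$ on a fixed neighborhood of $W$. Let $\chi_0$ be a smooth function supported in $(\frac34,\frac32)$ with $\chi_0(1)=1$. On this neighborhood, and for small $\tau\in\R$,
$$\ph_\tau=\ph_{\mathrm{flat}}+\sum_j\chi_0(2^j\tau)\,\psi_{t_j}$$
is a smooth family of closed, cohomologous $G_2$-structures. It equals $\widetilde\ph_{t_j}$ at $\tau=2^{-j}$.

As recalled before Theorem \ref{mainb}, the surface $S$ extends to a smooth family of coassociatives $P_\tau$, and after an isotopy we may assume that $P_\tau=S$. Apply Theorem \ref{mainb} with $\xi=0$ and $\tau=2^{-j}$ for large $j$. It gives coassociative embeddings of $M$ into $(X,\widetilde\ph_{t_j})$ that converge to $Q[P_\tau]$ as $\e\to0$. The limiting map has finite fibers by Theorems \ref{mainb}(ii) and \ref{main}(i), and it has critical points by Step 1. This contradicts the choice of $t_j$.
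\end{proof}

\appendix
\section{Appendix: Smoothness of the Graph}

This appendix proves Corollary \ref{Z2cor}. Near a point of $\mathcal Z$, choose oriented coordinates $(\zeta,z)\in\C^2$ such that $\mathcal Z=\{z=0\}$ and the metric along $\mathcal Z$ is $e^{2\phi(\zeta)}|d\zeta|^2+|dz|^2$. Fix a smooth local frame of $\Lambda^+P$. Below, $\del_\zeta^I$ and $\del_z^J$ denote arbitrary real partial derivatives in the two factors.

\begin{defn}\label{nondeg}
A $\Z_2$-harmonic self-dual 2-form is {\bf non-degenerate} if near each point of $\mathcal Z$
$$\alpha=\Re\big(c(\zeta)z^{1/2}\big)+R,\qquad|\del_\zeta^I\del_z^JR|\leq C_{IJ}|z|^{1-|J|}\quad\text{for all }I,J,$$
where $c$ is a smooth, nowhere vanishing section of $\Lambda^+P\otimes\C$ along $\mathcal Z$.
\end{defn}

Expansions of this type are the standard ones supplied by the theory of elliptic edge operators \cite{Mazzeo} (cf.\ \cite{DonMulti,He,Parker}). The substance of the definition is that $c$ has no zeros. The form need not be a smooth function of $z^{1/2}$, so the smoothness of its graph requires an argument.

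\begin{proof}[Proof of Corollary \ref{Z2cor}]
Let $\omega,\Theta$ be a local frame equal to $\frac i2(e^{2\phi}d\zeta\wedge d\bar\zeta+dz\wedge d\bar z)$ and $d\zeta\wedge dz$ along $\mathcal Z$, and write $\alpha=h\,\omega+\Re(w\,\Theta)$.

\medskip
\noindent{\bf Step 1: Change of variables.} The terms of order $|z|^{-1/2}$ in $d\alpha=0$ give $dz\wedge c=0$. Hence $c=c_0(\zeta)\,\Theta$ with $c_0\neq0$. Let $s=z^{1/2}$, and write $O_*(|s|^j)$ for a function whose derivatives $\del_\zeta^I\del_s^J$ are all $O(|s|^{j-|J|})$. Then
$$w=c_0(\zeta)s+O_*(|s|^2),\qquad h=O_*(|s|^2).$$
In particular, $(\zeta,s)\mapsto(\zeta,w)$ is a $C^1$-diffeomorphism near $s=0$. On an annulus $|s|\asymp\delta$, divide both $s$ and $w$ by $\delta$. The map then differs from multiplication by $c_0$ by $O(\delta)$ in every $C^k$, so its inverse has the corresponding property. This shows that $s=w/c_0+O_*(|w|^2)$. The closure of the graph is therefore given by
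$$z=w^2/c_0(\zeta)^2+O_*(|w|^3),\qquad h=O_*(|w|^2).$$
These functions, and all their $\zeta$-derivatives, are of class $C^{1,1}$.

\medskip
\noindent{\bf Step 2: Bootstrapping.} By continuity, $d\lambda$ vanishes on the closure of the graph. This is a smooth first-order system of four real equations for $(z,h)$ as functions of $(\zeta,w)$. At a point of $\mathcal Z$ the 1-jet of $(z,h)$ is zero. By \eqref{dlambda}, the parts of the equations that are linear in the first derivatives there are $z_{\bar w}$ and $ie^{2\phi}h_w+z_{\bar\zeta}$. Near that point the system can thus be written as
\begin{equation}\label{solved}
z_{\bar w}=G_1,\qquad h_w=G_2,
\end{equation}
where $G_1,G_2$ are smooth functions of $(\zeta,w,z,h,z_w,d_\zeta z,d_\zeta h)$, and the derivative of $G_1$ with respect to $z_w$ is small.

Suppose that every $\zeta$-derivative of $(z,h)$ is locally bounded in $C^{k,1/2}$ on the slices. By Step 1 this holds for $k=1$. On each slice, the first equation in \eqref{solved} is a uniformly elliptic system for $z$, in which $h$, $d_\zeta z$ and $d_\zeta h$ enter as data of class $C^{k,1/2}$. Interior Schauder estimates bound $z$ in $C^{k+1,1/2}$.

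Applying $\del_\zeta^I$ to the same equation gives a linear elliptic system for $\del_\zeta^Iz$. By induction on $|I|$, its coefficients and right side are bounded in $C^{k,1/2}$. So $\del_\zeta^Iz$ is also bounded in $C^{k+1,1/2}$. Since $h$ is real, the second equation in \eqref{solved} determines $d_wh$, and gives the same bounds for each $\del_\zeta^Ih$. By induction on $k$, both $z$ and $h$ are smooth.

\medskip
\noindent{\bf Step 3: Conclusion.} Let $M$ be the branched double cover of $P$ determined by $\ell$, with $(\zeta,w)$ as coordinates near the ramification surface. By Step 2, $\alpha$ extends to a smooth immersion $f:M\to\Lambda^+P$ with $f^*d\lambda=0$. By Step 1, this smooth structure is $C^1$-compatible with the usual one, so the two are diffeomorphic. The projection to $P$ has rank 2 along the ramification surface and rank 4 elsewhere. Hence $f$ is regular of degree 2. It is injective when $\alpha$ has no zeros on $P-\mathcal Z$. The remaining assertions follow from Theorem \ref{main}.
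\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{AIM} K. Astala, T. Iwaniec, and G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

\bibitem{BS} R. Bryant and S. Salamon, \emph{On the construction of some complete metrics with exceptional holonomy}, Duke Math. J. \textbf{58} (1989), 829--850.

\bibitem{CCW} A. Carbery, M. Christ, and J. Wright, \emph{Multidimensional van der Corput and sublevel set estimates}, J. Amer. Math. Soc. \textbf{12} (1999), 981--1015.

\bibitem{DonTwo} S. Donaldson, \emph{Two-forms on four-manifolds and elliptic equations}, Inspired by S. S. Chern, World Scientific, 2006, 153--172.

\bibitem{DonMulti} S. Donaldson, \emph{Deformations of multivalued harmonic functions}, Q. J. Math. \textbf{72} (2021), 199--235.

\bibitem{DS} S. Donaldson and D. Sullivan, \emph{Quasiconformal 4-manifolds}, Acta Math. \textbf{163} (1989), 181--252.

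\bibitem{Hamilton} R. Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. \textbf{7} (1982), 65--222.

\bibitem{HL} R. Harvey and H. B. Lawson, \emph{Calibrated geometries}, Acta Math. \textbf{148} (1982), 47--157.

\bibitem{He} S. He, \emph{The branched deformations of the special Lagrangian submanifolds}, Geom. Funct. Anal. \textbf{33} (2023); arXiv:2202.12282.

\bibitem{HPW} S. He, G. J. Parker, and T. Walpuski, \emph{The universal moduli space of non-degenerate $\Z/2\Z$ harmonic spinors}, arXiv:2609.02848.

\bibitem{Joyce96} D. Joyce, \emph{Compact Riemannian 7-manifolds with holonomy $G_2$. I}, J. Differential Geom. \textbf{43} (1996), 291--328.

\bibitem{Joyce00} D. Joyce, \emph{Compact manifolds with special holonomy}, Oxford University Press, 2000.

\bibitem{Joyce07} D. Joyce, \emph{Riemannian holonomy groups and calibrated geometry}, Oxford University Press, 2007.

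\bibitem{KN} J. J. Kohn and L. Nirenberg, \emph{Non-coercive boundary value problems}, Comm. Pure Appl. Math. \textbf{18} (1965), 443--492.

\bibitem{LPZ} Y. Li, D. Parise, and Y. Zhang, \emph{On the regularity of branching loci for $\Z_2$-harmonic spinors}, arXiv:2611.21174.

\bibitem{Lotay} J. Lotay, \emph{Desingularization of coassociative 4-folds with conical singularities}, Geom. Funct. Anal. \textbf{18} (2009), 2055--2100.

\bibitem{Mazzeo} R. Mazzeo, \emph{Elliptic theory of differential edge operators I}, Comm. Partial Differential Equations \textbf{16} (1991), 1615--1664.

\bibitem{McLean} R. McLean, \emph{Deformations of calibrated submanifolds}, Comm. Anal. Geom. \textbf{6} (1998), 705--747.

\bibitem{OR} O. Oleinik and E. Radkevich, \emph{Second order equations with nonnegative characteristic form}, Plenum Press, 1973.

\bibitem{Parker} G. J. Parker, \emph{Concentrating local solutions of the two-spinor Seiberg-Witten equations on 3-manifolds}, arXiv:2210.08148.

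\bibitem{ParkerDef} G. J. Parker, \emph{Deformations of $\Z_2$-harmonic spinors on 3-manifolds}, arXiv:2301.06245.

\bibitem{Takahashi} R. Takahashi, \emph{The moduli space of $S^1$-type zero loci for $\Z/2$-harmonic spinors in dimension 3}, Ph.D. thesis, Harvard University, 2015.

\bibitem{TaubesVW} C. H. Taubes, \emph{The behavior of sequences of solutions to the Vafa-Witten equations}, arXiv:1702.04610.

\bibitem{SLmulti} \emph{Harmonic multi-valued 1-forms and deformations of branched covers of special Lagrangians}, preprint, arXiv:2611.32284.

\end{thebibliography}
}
\end{document}
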